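\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\p}{\partial}
\newcommand{\op}{\operatorname}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\lk}{\operatorname{lk}}

\title{From periodic orbits to open books\\ for dynamically convex Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for a dynamically convex Reeb flow on the three-sphere, every finite collection of periodic orbits binds an open book whose pages are global surfaces of section. This applies to every strictly convex energy surface in $\R^4$, with no genericity assumption. In particular any two periodic orbits link positively, and each is a fibered, strongly quasipositive knot. We also prove that the minimal action is attained by an unknot of self-linking number $-1$, so that it equals the first ECH capacity and the cylindrical capacity. The proof produces $J$-holomorphic curves of arbitrary genus from surfaces minimizing the Thurston norm, and forces them to break until only planes remain.
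\end{abstract}

\tableofcontents

\section{Introduction}

Let $\lambda$ be a contact form for the standard contact structure $\xi$ on $Y=S^3$. It is \emph{dynamically convex} if every periodic Reeb orbit has Conley--Zehnder index at least $3$. Boundaries of smooth convex domains in $\R^4$ with positive definite second fundamental form are examples \cite{HWZ98}.

On the boundary of a strictly convex toric domain, the periodic orbits are the two axes together with Morse--Bott tori of positive torus knots, and any two of them link positively. There one can enumerate $J$-holomorphic curves in $\R\times Y$ by means of cascades, and so compute embedded contact homology (ECH) \cite{Y1,Y2}. Without symmetry no such enumeration is available, and the flow may be chaotic. We show that the positivity nevertheless survives.

Recall that a \emph{global surface of section} is a compact embedded surface, bounded by periodic orbits and elsewhere transverse to the flow, which every other trajectory meets in forward and backward time.

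\begin{theorem}\label{main}
Let $\lambda$ be dynamically convex. Every nonempty finite collection of simple periodic Reeb orbits, oriented by the flow, is the binding of an open book whose pages are global surfaces of section.
\end{theorem}

Such an open book supports $\xi$. A fibered knot supporting $\xi$ is strongly quasipositive \cite{He}, so we obtain the following.

\begin{corollary}\label{knots}
For a dynamically convex Reeb flow, any two distinct periodic orbits have positive linking number. Every simple periodic orbit is a fibered, strongly quasipositive knot, and its self-linking number is $2g-1$, where $g$ is its genus.
\end{corollary}

Thus the left-handed trefoil, the figure-eight knot and $5_2$ never occur as closed characteristics on a strictly convex hypersurface. Following \cite{HHR}, a \emph{Hopf orbit} is an unknotted periodic orbit with self-linking number $-1$.

\begin{theorem}\label{systole}
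If $\lambda$ is dynamically convex, then the minimal action of a periodic Reeb orbit is attained by a Hopf orbit.
\end{theorem}

The proof has two parts. The first shows that if a collection of orbits bounds a $J$-holomorphic curve in $\R^4$, then it links every orbit at least as much as some Hopf orbit does. For the second, let $K$ be any orbit and $B$ a Hopf orbit. For large $\kappa$ the class $K+\kappa B$ is fibered, and we decrease $\kappa$. A class on the boundary of the fibered cone still bounds a symplectic surface. By the first part it is then dual to a cross section of the flow, so it is fibered after all. Hence nothing stops us before $\kappa=0$.

\begin{remark}
Ghys \cite{Gh} calls a flow \emph{right-handed} if all pairs of invariant measures link positively. We prove this positivity when one of the two measures is a periodic orbit. We do not prove it for two aperiodic measures.
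\end{remark}

\subsection{Relations to other work}

Hofer, Wysocki and Zehnder \cite{HWZ98} proved that some orbit of a dynamically convex flow bounds a disk-like global surface of section. Hryniewicz \cite{Hr14} proved that the orbits with this property are exactly the Hopf orbits. We use both results. Sections of genus zero with several boundary components are treated in \cite{HSW}. The conclusion of Theorem \ref{main} is Ghys's theorem for right-handed flows \cite{Gh}, and Florio and Hryniewicz \cite{FH} established right-handedness under quantitative pinching conditions. To our knowledge even the positivity of linking numbers was unknown for general convex hypersurfaces. For uniformly convex domains, Abbondandolo, Edtmair and Kang \cite{AEK} proved that every orbit of minimal action is a Hopf orbit. Theorem \ref{systole} needs only dynamical convexity.

We must deform curves of high genus, which can have cusps. Automatic transversality \cite{HLS,We} can fail at such curves. For closed curves this difficulty is addressed in \cite{Sh,ST}. We replace transversality by a degree count in which curves are constrained to meet loops on a reference curve. The count rests on the topology of the Abel--Jacobi map \cite{Ma}, and was suggested by the adjunction relations of Ozsv\'ath and Szab\'o \cite{OS}. Almost complex structures that linearize the equation near Reeb orbits are used by Bao and Honda \cite{BH}. Lemma \ref{monotone} is Hutchings's linking filtration \cite{Hu16}. Section \ref{surfaces} combines Thurston's theory \cite{Th} with ideas of Bennequin \cite{Be} and Giroux \cite{Gi}. The final threshold argument is modeled on the rationality theorem of Mori theory.

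\subsection{Applications to ECH}

For a dynamically convex star-shaped domain in $\R^4$, the least action of a Hopf orbit equals the first ECH capacity \cite{HHR} and the cylindrical capacity \cite{Ed}. By Theorem \ref{systole}, both capacities equal the minimal action of a closed characteristic.

Now let $\lambda$ be dynamically convex and nondegenerate. In a global trivialization of $\xi$, the ECH index of $\alpha=\sum m_i\gamma_i$ is
\[
I(\alpha)=\sum_i m_i^2\slk(\gamma_i)+2\sum_{i<j}m_im_j\lk(\gamma_i,\gamma_j)+\sum_i\sum_{k=1}^{m_i}\op{CZ}(\gamma_i^k).
\]
Since $\op{CZ}(\gamma_i^k)\ge 2k+1$, Corollary \ref{knots} gives
\[
I(\alpha)\ge 2\sum_i m_i+2\sum_{i<j}m_im_j+2\sum_i m_i^2g(\gamma_i).
\]
So the ECH chain complex is nonnegatively graded, and the empty set is its only generator of index less than $2$. Its generators of index $2$ and $3$ are Hopf orbits.

\subsection{Outline}

Sections \ref{setup} and \ref{curves} give the dynamical and analytic setup. Section \ref{degree} contains the degree count, and Section \ref{breaking} uses it to break holomorphic curves. Section \ref{surfaces} constructs symplectic surfaces. Section \ref{end} removes the nondegeneracy assumptions and proves the two theorems.

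\section{Setup and positivity}\label{setup}

\begin{convention}
An \emph{orbit} is a simple periodic orbit of the Reeb vector field $R$. An \emph{orbit set} is a finite formal sum of orbits with positive integer coefficients, and $\Ac$ denotes action. We fix a global trivialization of $\xi$ and use it to measure winding numbers and the rotation number $\rho(\gamma)$ of the linearized flow. Dynamical convexity says that $\rho(\gamma)>1$ for every orbit. The self-linking number $\slk(\gamma)$ is the linking number of $\gamma$ with its push-off along the trivialization.
\end{convention}

For distinct orbits put $\gamma\cdot\gamma'=\lk(\gamma,\gamma')$. Put $\gamma\cdot\gamma=\rho(\gamma)+\slk(\gamma)$, which is the rotation number in the Seifert framing. Extend this pairing bilinearly.

Let $L=\bigcup\gamma_i$ be a link of orbits. Replacing each $\gamma_i$ by its torus of normal rays gives a compact manifold $Y_L$, to which the flow extends. A real combination $u=\sum u_i\gamma_i$ defines the class $\sum u_i\lk(\gamma_i,\cdot)\in H^1(Y_L;\R)$, also denoted by $u$. If $\eta$ is a closed form in this class and $\mu$ is an invariant probability measure on $Y_L$, set
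\[
u\cdot\mu=\int\eta(R)\,d\mu .
\]
If $\mu$ is carried by an orbit $\zeta$, or by the torus over $\zeta\subset L$, then $u\cdot\mu=(u\cdot\zeta)/\Ac(\zeta)$.

\begin{definition}
The combination $u$ is \textbf{positive} if $u\cdot\mu>0$ for every invariant probability measure $\mu$ on $Y_L$.
\end{definition}

It suffices to test ergodic measures. Positive combinations form an open convex cone. Enlarging $L$ does not affect positivity, since invariant measures both push forward and lift.

\begin{theorem}[Schwartzman, Fried; see \cite{Fr,Hr20}]\label{fried}
A positive $u$ is represented by a closed form $\eta$ with $\eta(R)>0$ on $Y_L$. If $\sum\gamma_i$ is positive, then $L$ binds an open book whose pages are global surfaces of section.
\end{theorem}

\begin{theorem}[\cite{HWZ98,Hr14}]\label{hwz}
A dynamically convex contact form, possibly degenerate, has a Hopf orbit. Each of its Hopf orbits bounds a disk-like global surface of section.
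\end{theorem}

It follows that each Hopf orbit $\gamma$ is positive. Indeed $\gamma\cdot\gamma=\rho(\gamma)-1>0$, and for an ergodic measure on $Y\setminus\gamma$ a typical trajectory crosses the disk with positive frequency. To prove Theorem \ref{main} it is enough to show that \emph{every} orbit is positive.

\section{Holomorphic curves and SFT type compactness}\label{curves}

\begin{definition}
Let $A>0$. A contact form is \textbf{$A$-linear} if every orbit $\gamma$ of action at most $A$ satisfies the following. First, $\rho(\gamma)>1$. Second, its iterates of action at most $A$ are nondegenerate. Third, it has a tubular neighborhood $\R/\Z\times D$, with coordinates $(t,z=x+iy)$ inducing the fixed trivialization, in which
\[
\lambda=\Big(\Ac(\gamma)-\tfrac12\langle S(t)z,z\rangle\Big)dt+\tfrac12(x\,dy-y\,dx)
\]
for a loop $S(t)$ of symmetric matrices.
\end{definition}

\begin{convention}
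In Sections \ref{curves}--\ref{breaking} the form $\lambda$ is $A$-linear, and the ends of holomorphic curves form orbit sets of action at most $A$. We identify $\R^4\setminus\{0\}$ with $(\R_s\times Y,\ \omega=d(e^s\lambda))$.
\end{convention}

Fix an $\R$-invariant almost complex structure $J_Y$ on $\R\times Y$ which sends $\p_s$ to a positive multiple of $R$, and which rotates positively a plane field $\xi'$ that is $C^0$-close to $\xi$. In thin disjoint tubes about the above orbits we require
\[
J_Y\p_s=\p_t+iS(t)z,\qquad \xi'=\ker dt,\qquad J_Y|_{\xi'}=i .
\]
If the tubes are thin enough then $\omega$ tames $J_Y$. An almost complex structure on $\R^4$ is \textbf{admissible} if it is tame and equals $J_Y$ outside a compact set.

In a tube the projection to the $(s,t)$-cylinder is holomorphic. So an end of multiplicity $q$ is eventually a graph $z(s,t)$, with $t\in\R/q\Z$, satisfying the linear equation
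\begin{equation}\label{linear}
\p_sz=\mathbf{A}z,\qquad \mathbf{A}=-i\p_t-S(t).
\end{equation}
We recall the spectrum of $\mathbf{A}$ from \cite[\S3]{HWZ95}. Eigenfunctions never vanish. For each $k\in\Z$, those with winding number $k$ span a plane $E^q_k$, and the eigenvalues increase strictly with $k$. Both eigenvalues on $E^q_k$ are negative if $k<q\rho$, both are positive if $k>q\rho$, and there is one of each sign if $k=q\rho$. The plane $E^q_{qk}$ is pulled back from $E^1_k$. A decaying solution of \eqref{linear} on a positive end has an expansion $\sum_k e^{s\mathbf{A}}v_k$ with \emph{coefficients} $v_k\in E^q_k$. If it is nonzero, its winding number for large $s$ is the largest $k$ with $v_k\neq0$.

By a \emph{curve} we mean a holomorphic current: a finite union, with multiplicities, of irreducible somewhere injective curves asymptotic to periodic orbits. We use the compactness theorem for such currents \cite[\S5]{Hu14}. A sequence of curves in $\R^4$ asymptotic to $\alpha$ subconverges to a possibly empty curve in $\R^4$, asymptotic to some $\beta$, together with a broken curve in $\R\times Y$ from $\alpha$ to $\beta$. The proof applies to our $J_Y$ although $\xi'\ne\xi$; compare \cite{BH}. Indeed $d\lambda$ is nonnegative on complex lines and vanishes only on $\op{span}(\p_s,R)$. Also $ds\wedge\lambda+d\lambda$ tames $J_Y$, and its integral over the part of a curve in $[s,s+1]\times Y$ is at most $2\Ac(\alpha)$.

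\begin{definition}
Write $\alpha\succeq\beta$ if $\Ac(\alpha)\ge\Ac(\beta)$ and $\alpha\cdot\zeta\ge\beta\cdot\zeta$ for every orbit $\zeta$, of any action. A nonempty orbit set is \textbf{effective} if some curve in $\R^4$, holomorphic for some admissible $J$, is asymptotic to it.
\end{definition}

\begin{lemma}\label{monotone}
If there is a broken curve in $\R\times Y$ from $\alpha$ to $\beta$, then $\alpha\succeq\beta$. If moreover $\Ac(\alpha)=\Ac(\beta)$, then it consists of trivial cylinders.
\end{lemma}

\begin{proof}
The claims about action follow from Stokes's theorem. For the other claim it suffices to treat an irreducible curve different from $\R\times\zeta$. Its intersection number with $\R\times\zeta$ is nonnegative. This number is the linking number of $\zeta$ with a high slice of the curve, minus that with a low slice. An end at $\zeta$ with multiplicity $q$ and winding number $k$ links $\zeta$ exactly $k+q\slk(\zeta)$ times. Finally $k\le q\rho(\zeta)$ at positive ends, and $k\ge q\rho(\zeta)$ at negative ends.
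\end{proof}

The next two sections prove the following.

\begin{theorem}\label{descent}
If $\alpha$ is effective, then $\alpha\succeq\gamma_1+\dots+\gamma_m$ for some $m\ge1$ and some Hopf orbits $\gamma_i$ with $\rho(\gamma_i)\le2$.
\end{theorem}

\section{A degree count near an embedded curve}\label{degree}

\subsection{Setup}

Let $W$ be an open four-manifold with $H_2(W)=0$, immersed in $\R^4$. Suppose it contains finitely many disjoint \emph{ends} $(s_0,\infty)\times\R/q_i\Z\times D$, on which the immersion is the $q_i$-fold cover of the tube about an orbit $\gamma_i$. Let $J$ be tamed by the pullback of $\omega$, and equal to the pullback of $J_Y$ on the ends. Let $C\subset W$ be a connected embedded $J$-holomorphic curve of genus $g$, consisting of a compact part and a decaying graph $z_i$ in each end. Fix integers $k_i<q_i\rho(\gamma_i)$ and set
\[
c=\sum_i(k_i+1),\qquad d=2g-2+c .
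\]
We assume $c\ge2$.

\begin{definition}
A \textbf{competitor} is an irreducible somewhere injective $J$-holomorphic curve $C'\subset W$ of genus at most $g$, consisting of a compact part and one graph $z_i+\sigma_i$ far out in each end, such that the coefficients of $\sigma_i$ vanish for $k>k_i$. We write $\ev(C')\in E:=E^{q_1}_{k_1}$ for the $k_1$-th coefficient of $\sigma_1$.
\end{definition}

Competitors converge if they converge as currents and are graphs above a common height. The first Chern class of $TW$ relative to our trivialization vanishes, so the normal bundle of $C$ has relative degree $-\chi(C)$. Since $H_2(W)=0$, a competitor $C'\ne C$ satisfies
\begin{equation}\label{count}
\#(C'\cap C)=2g-2+\sum_i\big(\op{wind}(\sigma_i)+1\big)\le d,
\qquad\text{with equality only if }\ev(C')\neq0 .
\end{equation}
The conditions on the $\sigma_i$ are imposed by exponential weights, for which the Conley--Zehnder indices are $2k_i+1$. So competitors of genus $g'$ have Fredholm index $2(g'+c-1)$.

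Choose embedded loops $a_1,b_1,\dots,a_g,b_g$ on $C$ such that $a_j$ crosses $b_j$ once and there are no other intersections. Choose a set $P\subset C$ of $c-2$ further points. All of these are to lie outside the ends. Consider the cycle
\[
T:a_1\times b_1\times\dots\times a_g\times b_g\longrightarrow\op{Sym}^d(C),\qquad
(x_1,\dots,x_{2g})\longmapsto x_1+\dots+x_{2g}+P .
\]
A competitor $C'\neq C$ is \textbf{special} if the divisor $C'\cap C$ lies in the image of $T$. By \eqref{count}, a special competitor has $\ev\ne0$. By positivity of intersections, a competitor which is a limit of special ones is special or equals $C$.

\subsection{The count}

\begin{proposition}\label{key}
Let $\Kc$ be a compact set of competitors. Let $\Kc^\circ\subset\Kc$ contain $C$ and be open in the space of all competitors. Suppose that, subject to $C$ being holomorphic, $J$ is generic on an open set met by every curve in $\Kc^\circ$. Let $\epsilon>0$, and suppose that no special curve in $\Kc\setminus\Kc^\circ$ has $|\ev|\le\epsilon$. Then for each $y\in E$ with $0<|y|<\epsilon$ there is a special curve in $\Kc$ with $\ev=y$.
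\end{proposition}

\begin{proof}
\textbf{Step 1.} We define a number $N(y)\in\Z/2$ for generic $y$ in the punctured disk. The curves of genus $g$ in $\Kc^\circ$ with $\ev=y$ form a manifold of dimension $2d-2g$. Those with $d$ intersections with $C$ form an open subset, which maps continuously to $\op{Sym}^d(C)$. Let $N(y)$ be the intersection number of this map with $T$.

To see that $N(y)$ is defined and independent of $y$, we show that the special curves of genus $g$ in $\Kc^\circ$ over a generic path of values $y$ form a compact set. By hypothesis their limits lie in $\Kc^\circ$, so we need only exclude a drop in genus. For each $j$, a special curve either meets $a_j$ and $b_j$ at distinct points or passes through $a_j\cap b_j$. Either condition has codimension two. The curve also contains $P$. So the special curves of genus less than $g$ over the path lie in spaces of dimension at most
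\[
2(g-1+c-1)-2g-2(c-2)-1=-1 ,
\]
which are empty.

\textbf{Step 2.} We linearize. Let $\mathbf{D}$ be the normal Cauchy--Riemann operator of $C$ with the above weights, and let $V=\ker\mathbf{D}$. The zeros of a nonzero element of $V$ are positive and satisfy \eqref{count}. A nonzero element of the cokernel would have at most $2g-2-d=-c$ zeros, all positive. So $\mathbf{D}$ is onto, as in \cite{HLS,We}. Since $c\geq2$, the same holds with $k_1$ lowered by one. Hence $\ev:V\to E$ is onto.

The competitors near $C$ are therefore graphs of normal sections, and they form a manifold with tangent space $V$. As $y\to0$, the special curves in $\Kc$ with $\ev=y$ converge to $C$. Their normal sections have size $O(|y|)$. Otherwise, after normalizing, they would subconverge to a nonzero element of $V$ with $d$ zeros and $\ev=0$. Rescaling by $1/|y|$, we conclude that $N$ is the intersection number of $T$ with the zero divisors of the sections in an affine space $\{\sigma\in V:\ev(\sigma)=y_0\}$, where $y_0\ne0$.

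\textbf{Step 3.} Deform $\mathbf{D}$ to a complex linear operator with $\mathbf{A}=-i\p_t$ on the ends. Keep the weights in the spectral gaps between the winding numbers $k_i$ and $k_i+1$. The zero counts of Step 2 hold throughout. So the operators and the maps $\ev$ stay onto, and the sections with $\ev=y_0$ and divisor in the image of $T$ stay bounded. The intersection number is therefore unchanged.

At the end of the deformation, $V$ is the space of holomorphic sections of a line bundle of degree $d\ge2g$ on the compactification $\overline C$, and $\ev$ is evaluation at the first puncture. The affine space is thus identified with the divisors of a complete linear system which avoid that puncture. The linear system is a regular fiber of the Abel--Jacobi map $\op{Sym}^d(\overline C)\to\op{Jac}(\overline C)$. The composition of $T$ with this map is a map of $2g$-tori inducing an isomorphism on $H_1$, so it has degree $\pm1$. Hence $N=1$. This gives the required curve for generic $y$, and then for all $y$ by compactness.
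\end{proof}

\section{Breaking of holomorphic curves}\label{breaking}

Call an effective orbit set $\alpha$ \textbf{minimal} if it is not a sum of two or more effective orbit sets, and there is no effective $\beta\preceq\alpha$ of smaller action. There are finitely many orbit sets of action at most $A$. So, by induction on action, Theorem \ref{descent} follows once we show that a minimal orbit set is a Hopf orbit with $\rho\le2$. In this section $\alpha$ is minimal.

\begin{lemma}\label{compact}
Let $J$ be admissible. Every curve asymptotic to $\alpha$ is irreducible and has multiplicity one. The curves asymptotic to $\alpha$ that meet a given compact set form a compact space, and above some common height they lie in the tubes about the orbits of $\alpha$.
\end{lemma}

\begin{proof}
There are no closed curves in $\R^4$, so the ends of each component form an effective orbit set. This proves the first claim. A sequence of curves meeting the compact set subconverges to a broken curve whose part in $\R^4$ is nonempty. That part is asymptotic to an effective $\beta\preceq\alpha$. By minimality $\Ac(\beta)=\Ac(\alpha)$, so Lemma \ref{monotone} shows that the other levels are trivial cylinders. The remaining claims follow.
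\end{proof}

\subsection{Reduction to a single end}

\begin{proposition}\label{single}
The orbit set $\alpha$ is a single orbit $\gamma$ with multiplicity one, and $\rho(\gamma)\le2$.
\end{proposition}

\begin{proof}
Suppose not. Choose an orbit $\gamma$ of $\alpha$, and let $w$ be the largest integer less than $\rho(\gamma)$. Since $\rho(\gamma)>1$ we have $w\ge1$.

\textbf{Step 1.} Fix an admissible $J$ and a point $p$ on some curve asymptotic to $\alpha$. The space $\mathcal{F}$ of curves through $p$ asymptotic to $\alpha$ is nonempty and compact. Above a common height, the part of $C\in\mathcal{F}$ in the tube about $\gamma$ is a branched cover of the $(s,t)$-cylinder. The sum of the $z$-coordinates of its sheets is a continuous single-valued function. It solves \eqref{linear} away from the branch values, hence everywhere. Let $\tau(C)\in E^1_w$ be its $w$-th coefficient. This can be read off at a fixed height, so $\tau:\mathcal{F}\to E_w^1$ is continuous. We shall show that the compact set $\tau(\mathcal{F})$ is open in the plane $E^1_w$, which is a contradiction.

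\textbf{Step 2.} Fix $C\in\mathcal{F}$. Let $q_i$ be the multiplicities of its ends, ordered so that the first end is at $\gamma$. Put
\[
k_1=q_1w,\qquad k_i=q_i-1\quad(i>1).
\]
Then $k_i<q_i\rho(\gamma_i)$. Our supposition gives $c=q_1w+1+\sum_{i>1}q_i\ge3$.

Let $\Sigma\to\R^4$ be the parametrization of $C$ by a connected punctured Riemann surface. It has finitely many critical points. By Micallef--White \cite{MW}, near each of them it parametrizes a complex algebraic branch, in a $C^1$ chart whose derivative at that point is complex linear. In particular it is locally injective. We can therefore thicken $\Sigma$ to a manifold $W$ as in Section \ref{degree}, which deformation retracts to $\Sigma$. For this we use small balls about the critical points, the $q_i$-fold covers of the tubes along the ends, and a normal disk bundle elsewhere. Pull $J$ back to $W$. The curve $\Sigma\subset W$ is singular only at the critical points, and we may assume that a chosen preimage of $p$ lies outside the ends.

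In a ball of radius $1/n$ about each critical point, replace the branch by a nearby Milnor fiber. After smoothing, this gives embedded surfaces $C_n\subset W$ whose genus $g$ is independent of $n$. Their tangent planes become uniformly close to complex lines. So $C_n$ is holomorphic for a smooth $J_n$, where $J_n\to J$ in $C^0$ and $J_n=J$ on the ends. We take $J_n$ generic outside the ends, subject to $C_n$ being holomorphic. Choose loops and a set $P_n$ on $C_n$ as in Section \ref{degree}. Since $c\ge3$, we can arrange that $P_n$ contains a point converging to the preimage of $p$.

\textbf{Step 3.} Let $W_0\subset W$ be a closed neighborhood of $\Sigma$, made of a compact part and a smaller closed tube in each end. Let $\Kc_n$ be the set of competitors of $C_n$ contained in $W_0$, and let $\Kc_n^\circ$ consist of those in its interior.

Above a fixed height these curves are bounded graphs solving \eqref{linear}, so they decay uniformly. Below that height they have bounded genus, and bounded area by Stokes's theorem. Hence Gromov compactness applies, both for fixed $n$ and as $n\to\infty$. In the second case we use its version for $C^0$-convergent almost complex structures \cite{IS}. A limit has no closed component, by exactness. Each component has a degree over the connected surface $\Sigma$, which can be computed at any end, and the total degree is one. So the limit is irreducible and has multiplicity one. In particular $\Kc_n$ is compact.

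We claim that there is $\epsilon>0$ such that, for large $n$, no special curve in $\Kc_n\setminus\Kc^\circ_n$ has $|\ev|\le\epsilon$. Otherwise a sequence of such curves converges to a $J$-holomorphic curve $C'$ which touches $\p W_0$ and has $\ev(C')=0$. Then $C'\ne\Sigma$, so their difference $\sigma_1$ on the first end is nonzero by unique continuation. The differences for the special curves have no zeros on that end, and have winding number $k_1$ by \eqref{count}. Zeros of $\sigma_1$ would be positive and hence would persist. So $\sigma_1$ also has no zeros there and has winding number $k_1$. This contradicts $\ev(C')=0$.

\textbf{Step 4.} Let $0<|y|<\epsilon$. Proposition \ref{key} gives special curves in $\Kc_n$ with $\ev=y$. Take a limit and map it to $\R^4$. The result is a curve $C'\in\mathcal{F}$. On the first end it differs from $C$ by $y$ in the coefficient of winding number $q_1w$. On any other end at $\gamma$ it differs only in coefficients of winding number less than $q_i$, which do not contribute to $\tau$. Hence $\tau(C')=\tau(C)+q_1y$. So $\tau(\mathcal{F})$ is open.
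\end{proof}

\subsection{Reduction to a plane}

\begin{proposition}
The orbit $\gamma$ is a Hopf orbit.
\end{proposition}

\begin{proof}
Take a curve asymptotic to $\gamma$. Smooth all its singular points using \cite{MW}, and cut off its graph far out on the end. This gives a connected embedded symplectic surface $C$ that agrees with $\R\times\gamma$ near infinity. It is holomorphic for some admissible $J$. Let $g$ be its genus.

We apply Section \ref{degree} with $W=\R^4$ and $k_1=1$, so that $c=2$. Choose an open ball $Z$ containing the loops $a_j,b_j$ and meeting $C$, with $J=J_Y$ outside $Z$. Make $J$ generic in $Z$, subject to $C$ being holomorphic. Let $\Kc$ be the set of competitors meeting $\overline Z$, and let $\Kc^\circ$ consist of those meeting $Z$. By Lemma \ref{compact} the set $\Kc$ is compact, so $\ev$ is bounded on it. The conclusion of Proposition \ref{key} therefore fails for large $\epsilon$. Hence some special competitor $C'$ misses $Z$.

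A special competitor meets all the loops, so $g=0$. Thus $C$ is an embedded plane and $\slk(\gamma)=-\chi(C)=-1$. Moreover $C'$ is a $J_Y$-holomorphic plane in $\R\times Y$ whose end has winding number $k\le1$. Its intersection number with $\R\times\gamma$ is $k+\slk(\gamma)\le0$, so the two are disjoint. Projecting $C'$ to $Y$ shows that a longitude of $\gamma$ is contractible in $Y\setminus\gamma$. By Dehn's lemma $\gamma$ is unknotted.
\end{proof}

This proves Theorem \ref{descent}.

\section{Symplectic surfaces from the fibered cone}\label{surfaces}

From now on $\lambda$ is any dynamically convex contact form. Fix a Hopf orbit $B$, and an orbit $K$ which is not a Hopf orbit.

\subsection{The fibered cone}

Since $B\cdot B>0$, the linearized flow along $B$ turns every ray positively in a suitable trivialization inducing the Seifert framing. So there are polar coordinates $(t,r,\vartheta)$ near $B$, with $\vartheta\in\R/\Z$, such that $d\vartheta(R)>0$ up to the boundary of $Y_B$. Near $B$, the form given by Theorem \ref{fried} equals $d\vartheta+dh$ with $h$ bounded. As $d(\log r)(R)$ is bounded, we may cut off $h$ by a slowly varying function of $\log r$. This extends the polar angle to a fibration $\vartheta:Y\setminus B\to\R/\Z$ with $d\vartheta(R)>0$. Its pages are disks on which $d\lambda>0$, and $K$ is a closed braid with $n=\lk(K,B)$ strands. A closed one-braid is unknotted with $\slk=-1$, so $n\ge2$.

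Let $M$ be the complement of thin tubes $N(K)$ and $N(B)$. It is fibered by $\vartheta$. Let $e$ be the Euler class of the tangent bundle of the fibers, trivialized on $\p M$ by the outward normal. We use the following results of Thurston \cite[Theorems 3--5]{Th}.
\begin{enumerate}
\item The classes in $H^1(M;\R)$ of closed forms which are nonsingular on $M$ and on $\p M$ form an open set. The closure $\mathcal{C}$ of its component containing $B$ is a rational polyhedral cone. On $\mathcal{C}$ the Thurston norm equals $-e$.
\item An essential surface in $M$, no component of which is isotopic to a fiber, can be isotoped to have only saddle tangencies with the fibers. Boundary curves whose slopes differ from those of the fibers can be kept transverse to the fibers.
\end{enumerate}
By Theorem \ref{fried} and convexity, every positive combination of $K$ and $B$ lies in $\mathcal{C}$.

\subsection{Construction of the surface}

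Let $a\ge1$ and $b\ge0$ be integers. Write $\ell$ and $m$ for Seifert longitudes and meridians. A surface dual to $aK+bB$ has boundary class $a\ell_K-bn\,m_K$ on $\p N(K)$ and $b\ell_B-an\,m_B$ on $\p N(B)$. Let $L(a,b)$ be the transverse link formed by the torus braids in these classes, placed very close to $K$ and $B$. If $b=0$ we omit the second braid.

\begin{proposition}\label{surface}
If $aK+bB\in\mathcal{C}$, then there is a properly embedded symplectic surface in $\R\times Y$ on which $s$ is bounded below and which equals $\R\times L(a,b)$ for large $s$.
\end{proposition}

This conclusion depends only on the transverse isotopy class of the link, because the trace of a slow transverse isotopy is symplectic; see \cite[\S2]{EG}.

\begin{proof}
\textbf{Step 1.} Represent $u=aK+bB$ by an essential norm minimizing surface $F\subset M$ without closed components, whose boundary curves on each torus are coherently oriented. These curves do not have the slopes of the fibers, since $a\geq 1$. So we may assume that they are linear and transverse to the fibers, and that all tangencies are saddles. Let $h_+$ and $h_-$ count the saddles at which the orientations of $F$ and the fiber agree and disagree, respectively. A vector field directing the level sets of $\vartheta|_F$ is a section of both tangent bundles. Counting its zeros gives
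\[
\chi(F)=-h_+-h_-,\qquad e(F)=-h_++h_- .
\]
These numbers are equal because $u\in\mathcal{C}$. So $h_-=0$, and $d\lambda|_F>0$ at every saddle.

\textbf{Step 2.} Each level set of $\vartheta|_F$ is a forest. Indeed, suppose one contains a simple closed curve. In its page this curve encloses some number $j$ of points of $K$, so $u$ takes the value $\pm aj$ on it. As the curve lies in $F$, this value is zero, so $j=0$. The curve is then contractible in $M$, and by incompressibility it bounds a disk in $F$. A real lift of $\vartheta$ has an interior extremum on this disk. This is impossible, since all tangencies are saddles.

It follows that there is a function $f:F\to\R$ with $df=0$ at the saddles and $df\wedge d\vartheta>0$ elsewhere. Near one level set we construct it as follows. Near a saddle, where $\vartheta=x^2-y^2+\text{const}$, take $f=\pm xy+\text{const}$. Since the level set has no cycles, the constants can be chosen so that $f$ extends with the required monotonicity along each edge. We then patch by a partition of unity in the variable $\vartheta$, which preserves both conditions.

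\textbf{Step 3.} Extend $F$ radially into $N(B)$. If $b>0$ this adds annuli of negative slope, which we stop very close to $B$. If $b=0$ it adds meridian disks. On the new part $dr\wedge d\vartheta>0$, and also $d\lambda>0$ because $dt(R)$ and $d\vartheta(R)$ are positive. Extend $f$ so that it decreases radially towards $B$ until it reaches a constant value at some radius $r_0$, and is constant from there on.

Let $\beta(r)$ be nondecreasing, equal to $r^2$ near $0$, and equal to $1$ for $r\geq r_0$ and outside $N(B)$. For $\Lambda\ge0$ the form
\[
\lambda_\Lambda=\lambda+\Lambda\beta\,d\vartheta
\]
is contact, and $K\cup B$ is positively transverse to its kernel. On the extended surface,
\[
e^{-f}d(e^f\lambda_\Lambda)=d\lambda+df\wedge\lambda+\Lambda\,(\beta\,df+d\beta)\wedge d\vartheta .
\]
The coefficient of $\Lambda$ is nonnegative. Where it vanishes, $df=0$ and $d\lambda>0$. So for large $\Lambda$ the graph $s=f$ is symplectic in the symplectization of $\lambda_\Lambda$.

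The boundary curves near $B$ are positively transverse if they are close enough to $B$. Those on $\p N(K)$ have $d\vartheta>0$. For large $\Lambda$ they are therefore positively transverse, and remain so when shrunk towards $K$. Attach the upward cylinder over the boundary and round the corner. Finally, Gray's theorem for the family $\lambda_\Lambda$ identifies the transverse isotopy class of the boundary with that of $L(a,b)$.
\end{proof}

\begin{corollary}\label{effective}
Let $\alpha=aK+bB\in\mathcal{C}$. Let $\lambda'$ be an $A$-linear form, $C^1$-close to $\lambda$, which has $K$ and $B$ as orbits. Suppose that for $\lambda'$ we have $\Ac(\alpha)\le A$, $\alpha\cdot K\ge0$ and $\alpha\cdot B\ge0$. Then $\alpha$ is effective for $\lambda'$.
\end{corollary}

\begin{proof}
By Gray's theorem, Proposition \ref{surface} holds for $\lambda'$. In our trivialization the braid about $K$ consists of parallel copies of a torus knot with $q$ strands and winding number $k$, where $\gcd(q,k)=1$ and $k/q=-bn/a-\slk(K)$. The inequality $\alpha\cdot K\ge0$ says that $k\le q\rho(K)$. So $E^q_k$ contains an eigenfunction $v$ with eigenvalue $\nu<0$.

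For $0<j<q$, the vector $v(t+j)$ is never a positive multiple of $v(t)$. Otherwise the two eigenfunctions would be proportional, hence equal, contradicting $\gcd(q,k)=1$. So for distinct small $\delta_l>0$ the curves $z=\delta_lv(t)$ form the required braid. Replace the cylinders over them by graphs $z=\delta_l\phi(s)v(t)$, where $\phi>0$ changes from a constant to $e^{\nu s}$. These graphs are $C^1$-close to $\R\times K$, hence symplectic, and they are holomorphic for large $s$. Do the same at $B$ if $b>0$. The resulting embedded symplectic surface is holomorphic for an admissible $J$.
\end{proof}

\section{Proof of the main theorems}\label{end}

\subsection{Approximation of the contact form}

\begin{proposition}\label{positive}
Let $a\ge1$ and $b\ge0$ be integers such that $\alpha=aK+bB$ lies in $\mathcal{C}$ and $\alpha\cdot K\ge0$. Then:
\begin{enumerate}
\item $\alpha$ is positive;
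\item $\alpha\cdot K\ge1$;
\item there is a Hopf orbit of action at most $\Ac(\alpha)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $A>\Ac(\alpha)+\Ac(B)$. Let $\Pi$ be the union of the orbits of action at most $A$, which is compact. Let $\mu$ be an ergodic probability measure on $Y_{K\cup B}$.

\textbf{Step 1.} We construct $A$-linear forms $\lambda_j$, and orbits $\zeta_j$ of $\lambda_j$, with the following properties.
\begin{itemize}
\item The forms converge to $\lambda$ in $C^1$, and their Reeb fields $R_j$ converge to $R$ in $C^1$ near $\Pi$.
\item $K$ and $B$ are orbits of $\lambda_j$, and the rotation number of $K$ is no smaller than it is for $\lambda$.
\item $(\alpha\cdot\zeta_j)/\Ac(\zeta_j)\to\alpha\cdot\mu$, where the left side is computed for $\lambda_j$.
\end{itemize}
If $\mu$ is carried by an orbit, or by the torus over one, let $\zeta_j$ be that orbit. Otherwise choose a recurrent, nonperiodic, $\mu$-typical point $x\notin\Pi$, and a small transverse disk through $x$. Consider the returns of $x$ to the disk which are closer to $x$ than all earlier returns. Each such trajectory segment can be closed by adding to $\lambda$ a term $H\,dt$ in a flow box away from $\Pi$. We support $H$ over a thin neighborhood of the straight segment joining the two endpoints, so the earlier passages are undisturbed. Its $C^1$ norm is bounded by a constant times the distance between the endpoints. This defines $\zeta_j$, and the third property follows from the ergodic theorem.

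Next make a $C^\infty$-small perturbation which keeps $K$, $B$ and $\zeta_j$ as orbits and makes all periodic orbits of action at most $A+1$ nondegenerate. At $K$ we use a small positive twist, if one is needed. Near each short orbit the form is now, in suitable coordinates, the $A$-linear model plus a term $O(|z|^3)\,dt$. Cut off that term in a thin tube, which misses $\zeta_j$ unless $\zeta_j$ is its core. This changes the Reeb field by an arbitrarily $C^1$-small amount, so it creates no orbit of action at most $A$. Finally, orbits of $\lambda_j$ of action at most $A$ subconverge to periodic orbits in $\Pi$, together with their rotation numbers. So they have $\rho>1$ for large $j$.

\textbf{Step 2.} We claim that there is $\delta>0$ with the following property for large $j$. If $\gamma$ is a Hopf orbit of $\lambda_j$ with $\Ac(\gamma)\le A$ and $\rho(\gamma)\le2$, then
\begin{equation}\label{uniform}
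\gamma\cdot\zeta\ge\delta\,\Ac(\zeta)\qquad\text{for every orbit $\zeta$ of $\lambda_j$.}
\end{equation}
It is enough to prove this along a subsequence of any sequence $\gamma_j$ of such orbits. We may assume that $\gamma_j$ converges in $C^2$ to a periodic orbit $\gamma_\infty$ of $\lambda$. A multiple cover has rotation number greater than $2$. So $\gamma_\infty$ is simple, and is therefore a Hopf orbit. By Theorems \ref{fried} and \ref{hwz}, its class is represented by a closed form $\eta$ on $Y_{\gamma_\infty}$ with $\eta(R)\ge2\delta$ for some $\delta>0$.

Choose diffeomorphisms $\psi_j$, converging to the identity in $C^2$, with $\psi_j(\gamma_j)=\gamma_\infty$. The fields $(\psi_j)_*R_j$ are tangent to $\gamma_\infty$. They converge to $R$ in $C^0$, and in $C^1$ near $\gamma_\infty$. So their lifts to $Y_{\gamma_\infty}$ converge uniformly, and $\eta((\psi_j)_*R_j)\ge\delta$ for large $j$. Integrating gives \eqref{uniform}.

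\textbf{Step 3.} For $\lambda_j$ we have $\alpha\cdot K\ge0$ and $\alpha\cdot B>0$. So $\alpha$ is effective by Corollary \ref{effective}. By Theorem \ref{descent} and \eqref{uniform}, there is a Hopf orbit $\gamma_j$ of $\lambda_j$, with $\rho(\gamma_j)\le2$, such that
\[
\Ac(\gamma_j)\le\Ac(\alpha),\qquad \alpha\cdot\zeta\ge\gamma_j\cdot\zeta\ge\delta\,\Ac(\zeta)\quad\text{for every orbit $\zeta$ of $\lambda_j$}.
\]
Taking $\zeta=\zeta_j$ gives $\alpha\cdot\mu\ge\delta>0$, which proves (1). Now take $\zeta=K$. Since $K$ is not a Hopf orbit, $\gamma_j\ne K$. So $\gamma_j\cdot K$ is a positive integer, and (2) follows in the limit. A subsequential limit of the $\gamma_j$ is a Hopf orbit of $\lambda$, as in Step 2. This proves (3).
\end{proof}

\subsection{The threshold argument}

\begin{proof}[Proof of Theorem \ref{main}]
By Section \ref{setup} it suffices to show that an orbit $K$ which is not a Hopf orbit is positive. Put $u_\kappa=K+\kappa B$ and
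\[
I=\{\kappa\ge0 : u_\kappa\in\mathcal{C}\ \text{ and }\ u_\kappa\cdot K\ge0\}.
\]
This set is closed and convex. It contains every $\kappa\ge0$ for which $u_\kappa$ is positive, and in particular all large $\kappa$. So $I=[\kappa_0,\infty)$ for some $\kappa_0\geq0$.

Suppose that $\kappa_0$ is irrational. Since $\mathcal{C}$ is a rational cone, we must have $u_{\kappa_0}\cdot K=0$. Choose integers $a,b\ge1$ with $0<b-a\kappa_0<1/n$. Then $b/a\in I$, and
\[
(aK+bB)\cdot K=n(b-a\kappa_0)<1 .
\]
This contradicts Proposition \ref{positive}(2).

So $\kappa_0$ is rational, and $u_{\kappa_0}$ is positive by Proposition \ref{positive}(1). Positivity is an open condition. If $\kappa_0>0$, then $I$ would contain numbers smaller than $\kappa_0$. Hence $\kappa_0=0$ and $K$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{systole}]
Let $K$ be an orbit of minimal action, and suppose that it is not a Hopf orbit. We have just shown that $0\in I$. Proposition \ref{positive}(3), applied with $(a,b)=(1,0)$, gives a Hopf orbit of action at most $\Ac(K)$.
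\end{proof}

\begin{thebibliography}{HWZ98}

\bibitem[AEK]{AEK} A. Abbondandolo, O. Edtmair, J. Kang, \emph{On closed characteristics of minimal action on a convex domain}, arXiv preprint (2024).

\bibitem[BH]{BH} E. Bao, K. Honda, \emph{Definition of cylindrical contact homology in dimension three}, J. Topol. \textbf{11} (2018).

\bibitem[Be]{Be} D. Bennequin, \emph{Entrelacements et \'equations de Pfaff}, Ast\'erisque \textbf{107--108} (1983).

\bibitem[Ed]{Ed} O. Edtmair, \emph{Disk-like surfaces of section and symplectic capacities}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[EG]{EG} J. Etnyre, M. Golla, \emph{Symplectic hats}, arXiv:2001.08978.

\bibitem[FH]{FH} A. Florio, U. Hryniewicz, \emph{Quantitative conditions for right-handedness of flows}, arXiv preprint (2021).

\bibitem[Fr]{Fr} D. Fried, \emph{The geometry of cross sections to flows}, Topology \textbf{21} (1982).

\bibitem[Gh]{Gh} \'E. Ghys, \emph{Right-handed vector fields \& the R\"ossler attractor}, Jpn. J. Math. \textbf{4} (2009).

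\bibitem[Gi]{Gi} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM Beijing (2002).

\bibitem[He]{He} M. Hedden, \emph{Notions of positivity and the Ozsv\'ath--Szab\'o concordance invariant}, J. Knot Theory Ramifications \textbf{19} (2010).

\bibitem[HLS]{HLS} H. Hofer, V. Lizan, J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. \textbf{7} (1997).

\bibitem[HWZ95]{HWZ95} H. Hofer, K. Wysocki, E. Zehnder, \emph{Properties of pseudo-holomorphic curves in symplectisations II}, Geom. Funct. Anal. \textbf{5} (1995).

\bibitem[HWZ98]{HWZ98} H. Hofer, K. Wysocki, E. Zehnder, \emph{The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. \textbf{148} (1998).

\bibitem[Hr14]{Hr14} U. Hryniewicz, \emph{Systems of global surfaces of section for dynamically convex Reeb flows on the 3-sphere}, J. Symplectic Geom. \textbf{12} (2014).

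\bibitem[Hr20]{Hr20} U. Hryniewicz, \emph{A note on Schwartzman--Fried--Sullivan theory, with an application}, J. Fixed Point Theory Appl. \textbf{22} (2020).

\bibitem[HHR]{HHR} U. Hryniewicz, M. Hutchings, V. Ramos, \emph{Hopf orbits and the first ECH capacity}, arXiv preprint (2023).

\bibitem[HSW]{HSW} U. Hryniewicz, P. Salom\~ao, K. Wysocki, \emph{Genus zero global surfaces of section for Reeb flows and a result of Birkhoff}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[Hu14]{Hu14} M. Hutchings, \emph{Lecture notes on embedded contact homology}, Bolyai Soc. Math. Stud. \textbf{26} (2014).

\bibitem[Hu16]{Hu16} M. Hutchings, \emph{Mean action and the Calabi invariant}, J. Mod. Dyn. \textbf{10} (2016).

\bibitem[IS]{IS} S. Ivashkovich, V. Shevchishin, \emph{Gromov compactness theorem for $J$-complex curves with boundary}, Int. Math. Res. Not. (2000).

\bibitem[Ma]{Ma} I. G. Macdonald, \emph{Symmetric products of an algebraic curve}, Topology \textbf{1} (1962).

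\bibitem[MW]{MW} M. Micallef, B. White, \emph{The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. \textbf{141} (1995).

\bibitem[OS]{OS} P. Ozsv\'ath, Z. Szab\'o, \emph{The symplectic Thom conjecture}, Ann. of Math. \textbf{151} (2000).

\bibitem[Sh]{Sh} V. Shevchishin, \emph{Pseudoholomorphic curves and the symplectic isotopy problem}, arXiv preprint (2000).

\bibitem[ST]{ST} B. Siebert, G. Tian, \emph{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. \textbf{161} (2005).

\bibitem[Th]{Th} W. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no.~339.

\bibitem[We]{We} C. Wendl, \emph{Automatic transversality and orbifolds of punctured holomorphic curves in dimension four}, Comment. Math. Helv. \textbf{85} (2010).

\bibitem[Y1]{Y1} Y. Yao, \emph{From cascades to $J$-holomorphic curves and back}, arXiv:2206.04334.

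\bibitem[Y2]{Y2} Y. Yao, \emph{Computing embedded contact homology in Morse--Bott settings}, arXiv:2211.13876.

\end{thebibliography}
\end{document}
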